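\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{condition}[equation]{Condition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\capacity}{\operatorname{cap}}
\newcommand{\Bcap}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
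\newcommand{\one}{\mathbf{1}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Wiener criterion without the Harnack inequality]
{Regular boundary points and the Wiener criterion without the Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a necessary and sufficient Wiener criterion for the generator of an arbitrary L\'evy process. No ellipticity, symmetry, scaling or absolute continuity is assumed.
The same criterion holds for Kolmogorov operators with Lipschitz coefficients in finitely or infinitely many variables, and under a lower Ricci curvature bound.
It comes with boundary estimates whose constants do not depend on the dimension.
For every nondegenerate symmetric stable operator, it reduces to an explicit series of Bessel capacities.
In the proof, a bound on the maximal correlation between two times replaces the usual Green function estimates.
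\end{abstract}

\maketitle

\section{Introduction}
Let $L$ be an operator of the form
\begin{equation}\label{eq_levy}
Lu=a^{ij}D_{ij}u+b^iD_iu+\int_{\bR^d}\bigl(u(\cdot+z)-u-z\cdot Du\,\one_{\abs z<1}\bigr)\,\nu(dz),
\end{equation}
where the coefficients are constant, $(a^{ij})\ge0$, and $\int\min(1,\abs z^2)\,d\nu<\infty$.
Up to a term of order zero, these are all the translation invariant operators that obey the positive maximum principle.
We also treat Kolmogorov operators
\begin{equation}\label{eq_kolm}
Lu=\tfrac12\tr\bigl(\sigma(x)\sigma(x)^*D^2u\bigr)+(\cA x+b(x))\cdot Du
\end{equation}
in finitely or infinitely many variables; see Conditions \ref{cond1}--\ref{cond4}.
In each case $L$ generates a Markov process $X$, whose laws solve the Fokker--Planck--Kolmogorov equation $\partial_t\mu=L^*\mu$.

For an open set $\Omega$ and $\lambda>0$, consider the Dirichlet problem
\begin{equation}\label{eq_dirichlet}
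\lambda u-Lu=f\quad\text{in }\Omega,\qquad u=0\quad\text{outside }\Omega.
\end{equation}
A point $x_0\in\partial\Omega$ is regular if $X$, started at $x_0$, leaves $\Omega$ immediately.
When the semigroup is strong Feller, this means that the solution of \eqref{eq_dirichlet} tends to zero at $x_0$ for every bounded $f$.

We show that $x_0$ is regular if and only if
\begin{equation}\label{eq_intro}
\int_1^\infty\Bigl(\int \hat u_\lambda\,d\mu_\lambda\Bigr)\,d\lambda=\infty.
\end{equation}
Here $\hat u_\lambda$ is the capacitary potential of the complement of $\Omega$ for $\lambda-L$, and $\mu_\lambda$ is the fundamental solution of the adjoint equation $\lambda\mu-L^*\mu=\delta_{x_0}$.
An equivalent series, taken over dyadic intervals of time, also decides regularity for $\partial_t-L$ in arbitrary space-time domains.

The usual tools are not available in this generality.
Already for stable operators with a singular L\'evy measure, the Harnack inequality can fail and the Green function can be infinite away from its pole \cite{BC10,BS07}.
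A general operator \eqref{eq_levy} has no natural family of annuli, and its transition probabilities may be singular.
In infinite dimensions there is no doubling measure.

For the Laplacian, regular points were characterized by Wiener \cite{Wiener}, and the corresponding boundary estimate is due to Maz'ya \cite{Mazya}.
Littman, Stampacchia, and Weinberger \cite{LSW63} treated divergence form equations, and Bauman \cite{Bauman85} treated non-divergence form equations with continuous coefficients.
Dong, Kim, and Kim \cite{DKK25a,DKK25c} proved that non-divergence and double divergence form operators with Dini mean oscillation coefficients have the same regular points as the Laplacian.
Their argument passes through two-sided Green function bounds.
The present paper starts from the question of what is left of the criterion when such bounds are false.

For the heat equation, Landis \cite{Landis} gave a criterion in terms of potentials, and Evans and Gariepy \cite{EG82} gave one in terms of capacities.
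The first was extended in \cite{KLT18,TU20}, using level sets of the fundamental solution at super-geometric levels.
Recent work in the second direction includes \cite{Garofalo,JKL,Kim26}.
For nonlocal operators, the criterion is known for kernels comparable to that of the fractional Laplacian \cite{KLL23}, and for Hunt processes whose Green function is comparable to a doubling function of the distance \cite{Hansen}.
For random walks, see \cite{IM60,Lamperti} and the finite variance case in \cite{Uchiyama}.

For arbitrary L\'evy processes, regularity of special sets is understood; the main example is Rogozin's test for a half-line \cite{Rogozin}.
The probability of hitting a general set can be estimated by an energy \cite{BPP95,FS89}, but this does not separate the contributions of different scales.
We are not aware of an earlier necessary and sufficient series test for all sets and all operators \eqref{eq_levy}, or of a boundary estimate of Wiener type that is independent of the dimension.

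The new point is that Wiener's criterion needs only a spectral gap in logarithmic time: the maximal correlation between $X_s$ and $X_t$ must be small when $s/t$ is small.
For sums of independent identically distributed variables, such a bound is a theorem of Dembo, Kagan, and Shepp \cite{DKS01}.
For diffusions we obtain it from gradient estimates in the style of Bakry and \'Emery \cite{BGL14}.
Dyadic blocks of time are traditional in the study of random walks, see for instance \cite{Kesten70}, and our iteration is related to the hitting estimate for walks on expanders \cite{AKS87}.

Two limitations should be stated.
First, like the criterion of Landis, \eqref{eq_intro} involves potentials, or equivalently weighted capacities.
Example \ref{ex_thorn} shows that unweighted capacities cannot suffice.
Second, our results apply to the operators of \cite{DKK25c} without lower-order terms (Remark \ref{rem_adj}), but we do not treat the unbounded lower-order coefficients allowed there.

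Section \ref{sec_main} lists the hypotheses and the results.
Section \ref{sec3} introduces the correlation condition, and Section \ref{sec4} relates \eqref{eq_intro} to a series.
Section \ref{sec5} proves the criterion under the correlation condition.
That condition is verified for constant coefficients in Section \ref{sec6} and for variable coefficients in Section \ref{sec7}.

\section{Main Results}\label{sec_main}

Throughout, $X$ is a Markov process with right-continuous paths in a complete separable metric space $S$.
We fix $x_0\in S$ and write $\bP=\bP_{x_0}$.
If $X$ is time-homogeneous, $P_t$ denotes its semigroup and $U_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$ its resolvent.
Any one of the following four conditions will be enough.

\begin{condition}\label{cond1}
$X$ is a L\'evy process in $\bR^d$ or in a separable Banach space.
\end{condition}

\begin{condition}\label{cond2}
$S$ is a separable Hilbert space, of finite or infinite dimension, and $X$ is the mild solution of
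\[
dX=(\cA X+b(X))\,dt+\sigma(X)\,dw,
\]
where $w$ is a cylindrical Wiener process.
The operator $\cA\le0$ is self-adjoint.
For some $\gamma\in[0,\frac12)$, $\delta\in(0,1]$, and $C,K<\infty$, and for all $x,y\in S$ and $0<t\le1$,
\begin{gather*}
\norm{e^{t\cA}}_{\rm HS}\le Ct^{-\gamma},\qquad \delta I\le\sigma(x)\sigma(x)^*\le\delta^{-1}I,\\
\abs{b(x)-b(y)}+t^\gamma\norm{e^{t\cA}(\sigma(x)-\sigma(y))}_{\rm HS}\le K\abs{x-y}.
\end{gather*}
\end{condition}

Under this condition the mild solution exists, is unique, and is a continuous Markov process \cite{DZ14}.
In $\bR^d$ one may take $\cA=0$ and $\gamma=0$.
The choice $\gamma=\frac14$ covers the stochastic heat equation on an interval with Lipschitz nonlinearities and nondegenerate multiplicative white noise.

\begin{condition}\label{cond3}
$X$ is the Brownian motion of an $\mathrm{RCD}(-K,\infty)$ space $(S,\dist,\mathfrak m)$, where $K\ge0$ and $\mathfrak m$ has full support.
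For example, $L=\Delta-\nabla V\cdot\nabla$ on a complete Riemannian manifold with $\mathrm{Ric}+\nabla^2V\ge-K$.
\end{condition}

\begin{condition}\label{cond4}
$S=\bR^d$, and $X$, which may be inhomogeneous in time, has a transition density such that, for some $\kappa\ge1$ and all $0\le s<t\le1$,
\[
\kappa^{-1}e^{-\kappa\abs{x-y}^2/(t-s)}\le(t-s)^{d/2}p(s,x;t,y)\le\kappa\, e^{-\abs{x-y}^2/(\kappa(t-s))}.
\]
\end{condition}

\begin{definition}\label{def_reg}
For a Borel set $E\subset(0,\infty)\times S$, let $T_E=\inf\{t>0:(t,X_t)\in E\}$.
We call $x_0$ regular for $E$ if $\bP(T_E=0)=1$.
A set $F\subset S$ is identified with $(0,\infty)\times F$.
A boundary point of an open set $\Omega\subset S$ is regular if it is regular for $F=S\setminus\Omega$.
\end{definition}

General sets $E$ correspond to $\partial_t-L$ in noncylindrical domains, with time counted backward from the boundary point.
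Put $t_k=2^{-k}$ and
\begin{equation}\label{eq_qk}
A_k=\{(t,X_t)\in E\text{ for some }t\in(t_{k+1},t_k]\},\qquad q_k=\bP(A_k).
\end{equation}
Thus $q_k$ is the value at $(0,x_0)$ of the capacitary potential of one dyadic slab of $E$.

\begin{main}[Theorem \ref{thm_wiener} and Lemmas \ref{lem_series}, \ref{lem_levy}, \ref{lem_hilbert}, \ref{lem_rcd}, \ref{lem_gauss}]\label{main1}
Assume one of Conditions \ref{cond1}--\ref{cond4}, and let $E$ be any Borel set.
Then $x_0$ is regular for $E$ if and only if
\[
\sum_{k=0}^\infty q_k=\infty.
\]
If $X$ is time-homogeneous and $F\subset S$ is Borel, then $x_0$ is regular for $F$ if and only if
\[
\int_1^\infty U_\lambda\hat u_{\lambda,F}(x_0)\,d\lambda=\infty,\qquad\text{where }\ \hat u_{\lambda,F}(x)=\bE_xe^{-\lambda T_F}.
\]
Moreover, there is an integer $m\ge1$ such that, for all $0\le n\le l$,
\begin{equation}\label{eq_upper}
\bP\bigl((t,X_t)\notin E\text{ for all }t\in(t_{l+1},t_n]\bigr)\le\exp\Bigl(-\frac1{4(m+1)}\sum_{k=n}^lq_k\Bigr).
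\end{equation}
If $q_k\le2^{-16}/m$ for $n\le k\le l$, then also
\begin{equation}\label{eq_lower}
\bP\bigl((t,X_t)\notin E\text{ for all }t\in(t_{l+1},t_n]\bigr)\ge\exp\Bigl(-8\sum_{k=n}^lq_k\Bigr).
\end{equation}
Under the four conditions one may take, respectively, $m=6$, $m=m(\delta,K,\gamma)$, $m=m(K)$, and $m=m(d,\kappa)$.
\end{main}

By the solution of \eqref{eq_dirichlet} we mean $u(x)=\bE_x\int_0^\tau e^{-\lambda t}f(X_t)\,dt$, where $\tau=T_{S\setminus\Omega}$.

\begin{main}\label{main2}
Let $X$ be time-homogeneous and strong Feller, and assume one of Conditions \ref{cond1}--\ref{cond4}.
Let $\Omega$ be open, $x_0\in\partial\Omega$, $F=S\setminus\Omega$, and $\lambda>0$.
The solution of \eqref{eq_dirichlet} tends to zero as $\Omega\ni x\to x_0$ for every bounded Borel $f$ if and only if $\sum q_k=\infty$.

Under Condition \ref{cond2} or \ref{cond3} the strong Feller property is automatic, and for $0\le n<l$,
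\begin{equation}\label{eq_modulus}
\bP_x(\tau>2^{-n})\le N2^{l/2}\dist(x,x_0)+\exp\Bigl(-\frac1{4(m+1)}\sum_{k=n}^{l-1}q_k\Bigr),
\end{equation}
where $N$ and $m$ depend only on $(\delta,K,\gamma)$, or only on $K$.
\end{main}

For stable operators the criterion becomes explicit.
Let $0<\alpha<2$, and let $L$ have the symbol $-\psi$, where
\begin{equation}\label{eq_stable}
\psi(\xi)=\int_{\mathbb S^{d-1}}\abs{\xi\cdot\theta}^\alpha\,\mu(d\theta)
\end{equation}
and $\mu$ is any finite measure not carried by a hyperplane through the origin.
Let $p_t$ be the heat kernel of $L$, let $\Bcap$ be the capacity associated with $H^{\alpha/2}(\bR^d)$, and put $Q_z=z+[0,1]^d$.

\begin{main}\label{main3}
A point $x_0$ is regular for a closed set $F\subset\bR^d$ with respect to the operator \eqref{eq_stable} if and only if
\[
\sum_{k=0}^\infty\sum_{z\in\mathbb Z^d}p_1(z)\,\Bcap\bigl(2^{k/\alpha}(F-x_0)\cap Q_z\bigr)=\infty.
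\]
\end{main}

The same method gives a Wiener test at infinity for every random walk on an abelian group.

\begin{main}\label{main4}
Let $(Z_n)$ be a random walk on a countable abelian group or a separable Banach space, and let $E_1,E_2,\ldots$ be Borel sets.
Then $\bP(Z_n\in E_n\text{ infinitely often})$ equals $1$ if
\[
\sum_{k=0}^\infty\bP\bigl(Z_n\in E_n\text{ for some }n\in(2^k,2^{k+1}]\bigr)=\infty,
\]
and equals $0$ otherwise.
\end{main}

\section{Preliminary}\label{sec3}

\subsection{Maximal correlation}
Write $\sd=\sqrt{\Var}$, and let $\norm\cdot$ be the norm of $L^2(\bP)$.
The maximal correlation of two random elements is
\[
\varrho(U,Y)=\sup\{\operatorname{Cov}(f(U),g(Y)):\ \sd f(U)\le1,\ \sd g(Y)\le1\}.
\]
It is the least constant with $\sd\bE[g(Y)\mid U]\le\varrho(U,Y)\sd g(Y)$ for all $g$, and it is symmetric in $U$ and $Y$.
The Markov property gives
\begin{equation}\label{eq_submult}
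\varrho(X_r,X_t)\le\varrho(X_r,X_s)\,\varrho(X_s,X_t),\qquad r<s<t.
\end{equation}
Since bounded continuous functions are dense in $L^2$, an upper bound for $\varrho(U,Y)$ is preserved under convergence in law of the pair $(U,Y)$.

\begin{condition}\label{condM}
There is an integer $m\ge1$ such that, under $\bP$,
\[
\varrho(X_{t_{k+m}},X_{t_k})\le\tfrac18\qquad\text{for all }k\ge0.
\]
\end{condition}

Let $\cF_t$ and $\cG_t$ be the completions of $\sigma(X_r:r\le t)$ and $\sigma(X_r:r\ge t)$.
By the measurable projection theorem, $A_k\in\cF_{t_k}\cap\cG_{t_{k+1}}$.
Hitting probabilities of Borel sets are universally measurable functions of the starting point, and we treat them as measurable without further comment.

\begin{lemma}\label{lem_mix}
Assume Condition \ref{condM}.
If $\Phi\in L^2$ is $\cG_{t_k}$-measurable, then
\[
\sd\bE[\Phi\mid\cF_{t_{k+m}}]\le\tfrac18\sd\Phi.
\]
\end{lemma}
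\begin{proof}
By the Markov property, $\bE[\Phi\mid\cF_{t_k}]=g(X_{t_k})$ for some $g$, and $\sd g(X_{t_k})\le\sd\Phi$.
Also $\bE[\Phi\mid\cF_{t_{k+m}}]=\bE[g(X_{t_k})\mid X_{t_{k+m}}]$.
\end{proof}

\subsection{Regular points and the Dirichlet problem}
The next lemma is classical.

\begin{lemma}\label{lem_cont}
Let $X$ be time-homogeneous and strong Feller.
A point $x_0\in\partial\Omega$ is regular if and only if the solution of \eqref{eq_dirichlet} tends to zero as $\Omega\ni x\to x_0$ for every bounded Borel $f$.
\end{lemma}
\begin{proof}
Put $v(x)=\bE_x(1-e^{-\lambda\tau})$.
Then $\abs u\le\lambda^{-1}\norm f_\infty v$, with equality for $f=1$.
For $0<r<t$, the Markov property gives
\begin{equation}\label{eq_usc}
\bP_x(\tau>t)\le\bP_x\bigl(X_s\in\Omega\text{ for all }s\in(r,t]\bigr)=P_rh(x)
\end{equation}
for a function $h$ with values in $[0,1]$.
If $x_0$ is regular, then $P_rh(x_0)\to0$ as $r\to0$.
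As $P_rh$ is continuous, $\bP_x(\tau>t)\to0$ as $x\to x_0$ for each $t>0$, and hence $v(x)\to0$.

If $x_0$ is not regular, then $v(x_0)>0$, and
\[
\bE[v(X_t);\tau>t]=\bE[1-e^{-\lambda(\tau-t)};\tau>t]\to v(x_0)\qquad\text{as }t\to0.
\]
Since $X_t\to x_0$, and $X_t\in\Omega$ on $\{\tau>t\}$, the function $v$ does not tend to zero at $x_0$.
\end{proof}

\section{Potential and Capacity}\label{sec4}
In this section $X$ is time-homogeneous and $E=F\subset S$.

\begin{definition}
The function $\hat u_{\lambda,F}(x)=\bE_xe^{-\lambda T_F}$ is the $\lambda$-capacitary potential of $F$.
The $\lambda$-capacity of $F$ seen from $x_0$ is
\[
\capacity_\lambda(F;x_0)=U_\lambda\hat u_{\lambda,F}(x_0).
\]
\end{definition}

This set function is increasing and subadditive.
It is the inner integral in \eqref{eq_intro}, with $\mu_\lambda=U_\lambda(x_0,\cdot)$.

Suppose that $X$ is a L\'evy process in $\bR^d$ with $U_\lambda(x,dy)=G_\lambda(y-x)\,dy$, and that $F$ is closed.
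By \cite[Section II.2]{Bertoin} there is a measure $e_{\lambda,F}$ on $F$, the equilibrium measure, whose mass is the usual $\lambda$-capacity of $F$ and which satisfies
\begin{equation}\label{eq_equil}
\hat u_{\lambda,F}(x)=\int G_\lambda(y-x)\,e_{\lambda,F}(dy)\qquad\text{for a.e. }x.
\end{equation}
Consequently,
\[
\capacity_\lambda(F;x_0)=\int_F(G_\lambda*G_\lambda)(y-x_0)\,e_{\lambda,F}(dy).
\]
For the Laplacian, the weight $G_\lambda*G_\lambda$ has size $r^{4-d}$ at distance $r=\lambda^{-1/2}$, and $\abs{d\lambda}=2r^{-3}dr$.
This accounts for the factor $r^{1-d}\,dr$ in the classical Wiener integral.

\begin{lemma}\label{lem_series}
There are absolute constants $c,C>0$ such that
\[
c\sum_{k\ge1}q_k\le\int_1^\infty\capacity_\lambda(F;x_0)\,d\lambda\le C\Bigl(1+\sum_{k\ge1}q_k\Bigr).
\]
\end{lemma}
\begin{proof}
Let $q(s,t)$ be the probability of visiting $F$ during $(s,t]$.
Let $a$ and $b-a$ be independent exponential variables of mean one.
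By the Markov property,
\[
\lambda\capacity_\lambda(F;x_0)=\bE\,q(a/\lambda,b/\lambda).
\]
If $a\le\frac14$, $b\ge1$, and $\lambda\in[2^{k-1},2^k]$, then $(a/\lambda,b/\lambda]\supset(t_{k+1},t_k]$.
This gives the lower bound.

For the upper bound, define $q_k\le1$ by \eqref{eq_qk} for all $k\in\mathbb Z$.
The interval $(a/\lambda,b/\lambda]$ meets $(t_{k+1},t_k]$ only if $\lambda\in(a2^k,b2^{k+1})$.
This range has measure $\log(2b/a)$ with respect to $d\lambda/\lambda$.
It meets $[1,\infty)$ for at most $2+\log_2^+b$ values of $k\le0$.
Therefore
\[
\int_1^\infty\capacity_\lambda(F;x_0)\,d\lambda\le\bE\Bigl[\log\frac{2b}a\Bigl(2+\log_2^+b+\sum_{k\ge1}q_k\Bigr)\Bigr].\qedhere
\]
\end{proof}

\section{Wiener criterion: the general case}\label{sec5}

\begin{theorem}[Wiener criterion]\label{thm_wiener}
Assume Condition \ref{condM}, and let $E\subset(0,\infty)\times S$ be a Borel set.
Then \eqref{eq_upper} holds, and \eqref{eq_lower} holds whenever $q_k\le2^{-16}/m$ for $n\le k\le l$.
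The probability $\bP(T_E=0)$ equals $1$ if $\sum q_k=\infty$, and equals $0$ otherwise.
\end{theorem}

\begin{proof}
\textbf{(Necessity)}
We have $T_E=0$ exactly when infinitely many $A_k$ occur.
If $\sum q_k<\infty$, this event has probability zero by the Borel--Cantelli lemma.

\medskip\noindent
\textbf{(Sufficiency)}
It is enough to prove \eqref{eq_upper}, because letting $l\to\infty$ then gives $\bP(T_E>t_n)=0$ for every $n$.
Choose a residue class modulo $m+1$ whose elements $k_1<\dots<k_J$ in $[n,l]$ satisfy
\[
\sum_{j=1}^Jq_{k_j}\ge\frac1{m+1}\sum_{k=n}^lq_k,
\]
and put $k_{J+1}=k_J+m+1$.
Define $f_0=1$ and
\[
f_j=\bE\Bigl[\prod_{i\le j}\one_{A_{k_i}^c}\Bigm|\cF_{t_{k_{j+1}}}\Bigr],\qquad a_j=\bE f_j,\qquad b_j=\sd f_j.
\]
By the Markov property, $f_j$ is a function of $X_{t_{k_{j+1}}}$.

Fix $j\ge1$, and write $A=A_{k_j}$ and $q=q_{k_j}$.
The variable $\Phi=\one_{A^c}f_{j-1}$ is $\cG_{t_{k_j+1}}$-measurable, and $f_j=\bE[\Phi\mid\cF_{t_{k_j+1+m}}]$.
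Hence $a_j=\bE\Phi$, and $b_j\le\frac18\sd\Phi$ by Lemma \ref{lem_mix}.
It follows that
\[
a_j^2+4b_j^2\le\norm\Phi^2=a_{j-1}^2+b_{j-1}^2-\norm{\one_Af_{j-1}}^2.
\]
On the other hand,
\[
qa_{j-1}^2=\norm{\one_Aa_{j-1}}^2\le2\norm{\one_Af_{j-1}}^2+2b_{j-1}^2.
\]
Combining the two inequalities and using $q\le1$, we obtain
\[
a_j^2+4b_j^2\le(1-\tfrac q2)a_{j-1}^2+2b_{j-1}^2\le(1-\tfrac q2)(a_{j-1}^2+4b_{j-1}^2).
\]
Iteration yields $a_J\le\exp(-\frac14\sum_jq_{k_j})$.
Since $a_J$ is at least the left side of \eqref{eq_upper}, that estimate is proved.

\medskip\noindent
\textbf{(Lower bound)}
Put $s_j=t_{n+jm}$.
Let $B_j$ be the union of the $A_k$ with $n+(j-1)m\le k<n+jm$ and $k\le l$.
Then $B_j\in\cF_{s_{j-1}}\cap\cG_{s_j}$ and $\beta_j:=\bP(B_j)\le2^{-16}$.
We now let $f_0=1$ and
\[
f_j=\bE[\one_{B_j^c}f_{j-1}\mid\cF_{s_j}],\qquad a_j=\bE f_j,\qquad b_j=\sd f_j.
\]
Each $f_j$ is a function of $X_{s_j}$, and $a_j=\bP(B_1^c\cap\dots\cap B_j^c)$.

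Fix $j\ge1$, and write $h=f_{j-1}-a_{j-1}$, $b=b_{j-1}=\norm h$, and $\bE'=\bE[\,\cdot\mid\cF_{s_j}]$.
Then
\begin{equation}\label{eq_split}
f_j-a_{j-1}=\bE'h-a_{j-1}\bE'\one_{B_j}-\bE'(\one_{B_j}h).
\end{equation}
Put $h'=\abs h\one_{\abs h>16b}$.
We have $\one_{B_j}\abs h\le16b\one_{B_j}+h'$ and $\bE h'\le b/16$.
Lemma \ref{lem_mix} gives $\norm{\bE'h}\le b/8$ and $\norm{\bE'h'}\le b/16+b/8$.
Since $16\sqrt{\beta_j}\le1/16$, we conclude from \eqref{eq_split} that
\[
b_j\le\norm{f_j-a_{j-1}}\le\tfrac38b_{j-1}+\sqrt{\beta_j}\,a_{j-1}.
\]
Taking expectations in \eqref{eq_split} gives
\[
a_j\ge(1-\beta_j)a_{j-1}-\sqrt{\beta_j}\,b_{j-1}.
\]
Set $r_j=b_j/a_j$ and $y_j=\beta_j+\sqrt{\beta_j}\,r_{j-1}$.
Starting from $r_0=0$, induction shows that
\[
y_j\le\tfrac14,\qquad a_j\ge(1-y_j)a_{j-1}>0,\qquad r_j\le\tfrac12r_{j-1}+\tfrac43\sqrt{\beta_j}\le1.
\]
The last recursion implies $(\sum r_j^2)^{1/2}\le\frac83(\sum\beta_j)^{1/2}$.
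By the Cauchy--Schwarz inequality, $\sum y_j\le\frac{11}3\sum\beta_j$.
Finally, $1-y\ge e^{-2y}$ for $0\le y\le\frac14$, and $\sum\beta_j\le\sum_{k=n}^lq_k$.
This proves \eqref{eq_lower}.
\end{proof}

\begin{remark}
We have $q_k\ge\bP((t,X_t)\in E)$ for $t\in(t_{k+1},t_k]$.
Under Condition \ref{condM}, $x_0$ is therefore regular whenever
\[
\int_0^1\bP\bigl((t,X_t)\in E\bigr)\,\frac{dt}t=\infty.
\]
With Lemma \ref{lem_levy}, this extends the sufficiency part of Rogozin's test \cite{Rogozin} from half-lines to all Borel sets, in any dimension.
\end{remark}

\begin{example}
Some hypothesis is needed, even for smooth coefficients.
Let $X_t=(t,w_t,Y_t)$, where $w$ is a Brownian motion and $Y_t=\int_0^t\varphi(s,w_s)\,ds$.
Here $\varphi\ge0$ is smooth with bounded derivatives, and it is positive exactly on the union of the sets $D_j=(s_j,2s_j)\times(j\sqrt{s_j},\infty)$.
The probability $\pi_j>0$ that $(t,w_t)$ enters $D_j$ does not depend on $s_j$, and $\sum\pi_j<\infty$.
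Choose $s_j\downarrow0$ with $\pi_j\log(1/s_j)\to\infty$.
Almost surely $Y_t=0$ for small $t$, so the origin is not regular for $\{Y>0\}$.
However, $q_k\ge\pi_j$ whenever $t_k\ge2s_j$, so $\sum q_k=\infty$.
\end{example}

\section{Wiener criterion: constant coefficients}\label{sec6}

The following lemma is a special case of the inequality in \cite{DKS01}. We include its short proof.

\begin{lemma}\label{lem_levy}
Let $\xi_1,\ldots,\xi_n$ be independent and identically distributed in a countable abelian group or a separable Banach space.
Then $\varrho(\xi_1,\xi_1+\dots+\xi_n)^2\le1/n$.
In particular, Condition \ref{cond1} implies Condition \ref{condM} with $m=6$.
\end{lemma}
\begin{proof}
Let $\Phi=g(\xi_1+\dots+\xi_n)$ have mean zero, and put $\Phi_i=\bE[\Phi\mid\xi_i]$.
The $\Phi_i$ are independent and centered, hence orthogonal.
They have equal norms by commutativity, and $\bE\Phi\Phi_i=\norm{\Phi_i}^2$.
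Bessel's inequality gives $n\norm{\Phi_1}^2\le\norm\Phi^2$.
For a L\'evy process, apply this to the increments over $64$ equal subintervals of $[0,t_k]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
The convergent case follows from the Borel--Cantelli lemma.
For the other case, fix $l$, and put $X_t=Z_{\lfloor2^lt\rfloor}$ and $E=\{(2^{-l}n,y):n\ge1,\ y\in E_n\}$.
Condition \ref{condM} holds with $m=6$.
Indeed, Lemma \ref{lem_levy} applies when $k\le l-6$, and $X_{t_{k+6}}=Z_0$ is constant otherwise.
By \eqref{eq_upper}, for $0\le a<l$,
\[
\bP\bigl(Z_n\notin E_n\text{ for }2^a<n\le2^l\bigr)\le\exp\Bigl(-\frac1{28}\sum_{k=a}^{l-1}\bP\bigl(Z_n\in E_n\text{ for some }n\in(2^k,2^{k+1}]\bigr)\Bigr).
\]
Let $l\to\infty$.
\end{proof}

We turn to the operator \eqref{eq_stable}, for which $\psi(\xi)\simeq\abs\xi^\alpha$.
In the rest of this section, constants may depend on $L$.
Although positive solutions need not satisfy a Harnack inequality, the single function $p_t$ satisfies one.
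The lower bound in the first step below is of a known type; compare \cite{Watanabe}.

\begin{lemma}\label{lem_kernel}
If $t\in[\frac18,1]$, $s\in[\frac12,4]$, and $\abs{y-y'}\le\sqrt d$, then $p_t(y)\le Cp_{t+s}(y')$.
\end{lemma}
\begin{proof}
We first show that, with $M=d(1+\alpha)$,
\begin{equation}\label{eq_poly}
p_s(y)\ge c(1+\abs y)^{-M},\qquad s\in[\tfrac12,4].
\end{equation}
The jumps of $X$ have the form $r\theta$, with intensity $c\abs r^{-1-\alpha}\,dr\,\mu(d\theta)$ on $\bR\times\mathbb S^{d-1}$.
Choose disjoint caps $C_1,\ldots,C_d$ with $\mu(C_i)>0$ such that the matrices with columns $\theta_i\in C_i$ have uniformly bounded inverses.
Let $Y_i$ be the sum of the jumps up to time $1$ with $\theta\in C_i$ and $\abs r>1$.
The variables $Y_1,\ldots,Y_d$ and $X_1-\sum Y_i$ are independent.

Considering the events of no jump and of one jump, we see that the law of $Y_i$ dominates a positive multiple of the law of $R_i\Theta_i$.
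Here $\Theta_i$ has law $\mu(\cdot\mid C_i)$, and $R_i$ is independent of it, with an atom at $0$ and density $c\abs r^{-1-\alpha}$ on $\abs r>1$.
Given the $\Theta_i$, write $y=\sum r_i\Theta_i$, where $\abs{r_i}\le C\abs y$.
Each event $\abs{R_i-r_i}\le2$ has probability at least $c(1+\abs y)^{-1-\alpha}$.
Hence, for a fixed large $R$,
\[
\bP_0(\abs{X_1-y}\le R)\ge c(1+\abs y)^{-M}.
\]
The function $p_1$ is continuous and $p_1(0)>0$.
By scaling, $p_T\ge c$ on $B_R$ for some large $T$.
Thus $p_{1+T}(y)\ge c(1+\abs y)^{-M}$, and \eqref{eq_poly} follows by scaling.

Now write $p_t=\eta_t*g_t$, where $\eta_t$ is the law of the sum of the jumps longer than one, and $g_t$ is the density of the remainder.
We have $\hat g_t=e^{-t\psi_1}$, where $\psi_1$ is smooth, its derivatives have at most linear growth, and $\psi_1\ge c\abs\xi^\alpha-C$.
So $g_t$ is bounded in the Schwartz space for $t\in[\frac18,1]$.
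By \eqref{eq_poly},
\[
g_t(y)\le C(1+\abs y)^{-M}\le C(g_t*p_s)(y').
\]
Convolution with $\eta_t$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $x_0=0$, and let $h(K,I)$ be the probability of visiting $K$ during the time interval $I$.
Let $K\subset Q_z$ be compact, and put $e=e_{1,K}$.
The mass of $e$ is the capacity of $K$ for the form $\int(1+\psi)\abs{\hat u}^2$, see \cite{FOT11}, so $e(K)\simeq\Bcap(K)$.

Let $\zeta$ be an independent exponential time of mean one, and let $\Lambda$ be the supremum of the times before $\zeta$ at which $X$ visits $K$.
By \eqref{eq_equil}, for $t>0$,
\[
\bP(\Lambda>t)=e^{-t}P_t\hat u_{1,K}(0)=\int_t^\infty e^{-s}\int p_s(y)\,e(dy)\,ds.
\]
If $X$ visits $K$ during $(\frac18,\frac14]$ and $\zeta\in(\frac14,\frac12)$, then $\Lambda\in(\frac18,\frac12)$.
If $\Lambda\in(2,4)$, then $X$ visits $K$ during $(2,4]$.
Lemma \ref{lem_kernel} therefore gives
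\begin{equation}\label{eq_cube}
c\,h\bigl(K,(\tfrac18,\tfrac14]\bigr)\le p_1(z)\Bcap(K)\le C\,h\bigl(K,(2,4]\bigr).
\end{equation}

Put $F_k=2^{k/\alpha}F$.
By scaling, $h(F_k,(\frac18,\frac14])=q_{k+2}$ and $h(F_k,(2,4])=q_{k-2}$.
The mean number of cubes $Q_z$ that $X$ meets within time $2$ is bounded, uniformly in the starting point.
Indeed, after meeting $Q_z$, the process spends a mean time at least $c$ in the unit neighborhood of $Q_z$ during the next unit of time, and these neighborhoods have bounded overlap.
The strong Markov property at the first visit to $F_k$ after time $2$ now yields
\[
\sum_zh\bigl(F_k\cap Q_z,(2,4]\bigr)\le C\,h\bigl(F_k,(2,4]\bigr).
\]
Summing \eqref{eq_cube} over $z$, we obtain, for $k\ge2$,
\[
c\,q_{k+2}\le\sum_zp_1(z)\Bcap(F_k\cap Q_z)\le C\,q_{k-2}.
\]
The middle sum is bounded for every $k$, since $\sum_zp_1(z)<\infty$ by Lemma \ref{lem_kernel}.
Theorem \ref{thm_wiener} and Lemma \ref{lem_levy} finish the proof.
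\end{proof}

The next example shows that the weight cannot be removed.
In contrast with \cite{LSW63,DKK25c}, operators with comparable capacities may have different regular points.

\begin{example}\label{ex_thorn}
Write $x=(x_1,x')\in\bR\times\bR^n$, where $n>2\alpha$, and let
\[
L=-(-D_1^2)^{\alpha/2}-(-\Delta_{x'})^{\alpha/2}.
\]
For $j\ge1$, let $r_j=2^{-j}$, $0<\theta_j\le\frac14$, and $\rho_j=\theta_jr_j$.
Put $F_j=[r_j/2,r_j]\times\overline B_{\rho_j}$ and $F=\{0\}\cup\bigcup F_j$.
We claim that the origin is regular for $F$ if and only if $\sum\theta_j^\alpha=\infty$.

The two components of $X$ are independent, and the first has density comparable to $\min(t^{-1/\alpha},t\abs y^{-1-\alpha})$.
If $t_k\le\rho_j^\alpha<2t_k$, then $\bP(X_{t_k}\in F_j)\ge c\theta_j^\alpha$.
The $F_j$ are disjoint up to null sets, so $\sum q_k\ge c\sum\theta_j^\alpha$.
Sufficiency follows from Theorem \ref{thm_wiener}.

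Conversely, after hitting $F_j$ the process spends a mean time at least $c\rho_j^\alpha$ within distance $\rho_j$ of $F_j$.
Hence
\[
\bP(T_{F_j}<\infty)\le C\rho_j^{-\alpha}\int_0^\infty tr_j^{-\alpha}\min(1,\rho_j^nt^{-n/\alpha})\,dt\le C\theta_j^\alpha.
\]
Points are polar, so the Borel--Cantelli lemma gives necessity.

For $-(-\Delta)^{\alpha/2}$ in $\bR^{1+n}$, the same argument with the Green function $c\abs x^{\alpha-1-n}$ gives $\bP(T_{F_j}<\infty)\le C\theta_j^{n-\alpha}$.
Thus, for $\theta_j=\frac14j^{-1/\alpha}$, the origin is regular for $L$ and irregular for the fractional Laplacian, although the two symbols are comparable.
\end{example}

\section{Wiener criterion: variable coefficients}\label{sec7}

\begin{lemma}\label{lem_hilbert}
Assume Condition \ref{cond2}.
There is $N=N(\delta,K,\gamma)$ such that, for $0<s<t\le1$ and bounded Borel $f$,
\begin{equation}\label{eq_two}
\varrho(X_s,X_t)^2\le\frac{Ns}{t-s},\qquad\abs{P_tf(x)-P_tf(y)}\le\frac N{\sqrt t}\norm f_\infty\dist(x,y).
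\end{equation}
In particular, Condition \ref{condM} holds with $m=m(\delta,K,\gamma)$.
\end{lemma}

The second inequality is known; see \cite{PZ95}.

\begin{proof}
Suppose first that $\dim S<\infty$.
Let $X^x$ and $X^y$ be the solutions starting at $x$ and $y$, driven by the same noise.
The mild formulation shows that $\varDelta(t)=\bE\abs{X^x_t-X^y_t}^2$ satisfies
\[
\varDelta(t)\le3\abs{x-y}^2+3K^2\int_0^t\bigl(1+(t-r)^{-2\gamma}\bigr)\varDelta(r)\,dr,\qquad t\le1.
\]
The singular Gronwall inequality gives $\varDelta(t)\le N_0\abs{x-y}^2$, with $N_0=N_0(K,\gamma)$.
Let $\varphi\in C^1_b$.
Write $\varphi(X^x_t)-\varphi(X^y_t)$ as an integral of $D\varphi$ along a segment, apply the Cauchy--Schwarz inequality, and let $y\to x$.
We obtain
\begin{equation}\label{eq_grad}
\abs{DP_t\varphi}^2\le N_0P_t\abs{D\varphi}^2,\qquad0<t\le1.
\end{equation}

Fix $f\in C^1_b$, and put $u(r,\cdot)=P_{t-r}f$.
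The coefficients are Lipschitz and uniformly elliptic, so interior Schauder theory shows that $u$ is of class $C^{1,2}$ for $r<t$.
Set
\[
V(r)=\Var u(r,X_r),\qquad g(r)=\bE\abs{Du(r,X_r)}^2.
\]
By It\^o's formula, $V(r)=\int_0^r\bE\abs{\sigma^*Du}^2(r',X_{r'})\,dr'$, so that $\delta g\le V'\le\delta^{-1}g$.
Since $u(r,\cdot)=P_{r'-r}u(r',\cdot)$, inequality \eqref{eq_grad} gives $g(r)\le N_0g(r')$ for $r<r'<t$.
Averaging over $r'\in(s,t)$, we find
\[
g(r)\le\frac{N_0}{\delta(t-s)}V(t),\qquad0\le r\le s<t.
\]
Hence $V(s)\le N_0\delta^{-2}s(t-s)^{-1}V(t)$, which is the first inequality in \eqref{eq_two}.
The case $r=s=0$ gives $\abs{DP_tf(x_0)}^2\le N_0(\delta t)^{-1}\norm f_\infty^2$.
As $x_0$ is arbitrary, the second inequality follows for $f\in C^1_b$.
It is a bound in total variation, so it extends to Borel $f$.

Now let $\dim S=\infty$.
The operator $e^{t\cA}$ is compact, so $\cA$ has an orthonormal basis of eigenvectors.
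Let $\Pi_n$ be the projection onto the first $n$ of them.
Let $X^n$ solve the equation in $\Pi_nS$ with coefficients $\cA$, $\Pi_nb$, and $\Pi_n\sigma$, starting at $\Pi_nx_0$.
The preceding argument applies to $X^n$ with the same $\delta$, $K$, and $\gamma$.
Moreover, $\varDelta_n(t)=\bE\abs{X_t-X^n_t}^2$ satisfies
\[
\varDelta_n(t)\le\bE\abs{(I-\Pi_n)X_t}^2+2K^2\int_0^t\bigl(1+(t-r)^{-2\gamma}\bigr)\varDelta_n(r)\,dr.
\]
The first term on the right tends to zero boundedly, so $\varDelta_n(t)\to0$ for each $t\le1$.
Both inequalities in \eqref{eq_two} are preserved under convergence in law.
\end{proof}

\begin{lemma}\label{lem_rcd}
Under Condition \ref{cond3}, \eqref{eq_two} holds with $N=N(K)$, and hence Condition \ref{condM} holds with $m=m(K)$.
If $K=0$, then $\varrho(X_s,X_t)^2\le s/t$ for all $0<s<t$.
\end{lemma}
\begin{proof}
We use the following facts from \cite{AGMR15,AGS14,AGS15}; for manifolds, see \cite[Section 4.7]{BGL14}.
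The measures $P_t(x,\cdot)$ are absolutely continuous with respect to $\mathfrak m$.
For bounded $f$, the function $P_tf$ is Lipschitz with constant at most $e^{Kt}(2t)^{-1/2}\norm f_\infty$.
Finally, with $\Gamma$ the squared gradient, the local Poincar\'e inequalities
\[
2te^{-2Kt}\,\Gamma(P_tf)\le P_tf^2-(P_tf)^2\le2te^{2Kt}P_t\Gamma(f)
\]
hold $\mathfrak m$-a.e., the first for $f\in L^2$ and the second for $f\in W^{1,2}$.

Let $f\in L^2\cap L^\infty$ and $\varphi=P_{t-s}f$.
Put $V(s)=\Var\varphi(X_s)$ and $V(t)=\Var f(X_t)$.
Both $\varphi$ and $\Gamma(\varphi)$ are bounded, so the second inequality for $\varphi$ at time $s$ holds everywhere by continuity.
Therefore
\[
V(s)\le2se^{2Ks}P_s\Gamma(\varphi)(x_0)\le\frac{se^{2Kt}}{t-s}\,P_s\bigl(P_{t-s}f^2-\varphi^2\bigr)(x_0)=\frac{se^{2Kt}}{t-s}\bigl(V(t)-V(s)\bigr).
\]
Such functions $f$ are dense in $L^2$ of the law of $X_t$, and the assertions follow.
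\end{proof}

The next proof adapts the Lyapunov function argument of \cite{BBCG08}.

\begin{lemma}\label{lem_gauss}
Under Condition \ref{cond4}, there are $N\ge1$ and $\theta\in(0,1]$, depending only on $d$ and $\kappa$, such that
\begin{equation}\label{eq_power}
\varrho(X_s,X_t)^2\le N(s/t)^\theta
\end{equation}
for $0<s\le t\le1$.
In particular, Condition \ref{condM} holds with $m=m(d,\kappa)$.
If the Gaussian bounds hold for all times, then so does \eqref{eq_power}.
\end{lemma}
\begin{proof}
All constants depend only on $d$ and $\kappa$.
By \eqref{eq_submult}, it suffices to find $\epsilon\in(0,\frac12]$ and $\varrho_0<1$ with $\varrho(X_{\epsilon t},X_t)\le\varrho_0$.
By translation and scaling, we may take $x_0=0$ and $t=1$.

Put $U=X_\epsilon/\sqrt\epsilon$ and $Y=X_1$.
Let $U'$ be a copy of $U$ that is conditionally independent of $U$ given $Y$.
For bounded $f$,
\[
\mathcal E(f):=\tfrac12\bE\bigl(f(U)-f(U')\bigr)^2=\Var f(U)-\Var\bE[f(U)\mid Y].
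\]
We must show that $\Var f(U)\le C\mathcal E(f)$.

The conditional density of $U$ given $Y=y$ is at most $Ce^{-\abs u^2/\kappa}e^{\kappa\abs y^2}$.
Jensen's inequality, applied to $e^{\abs U^2/2\kappa}$, gives $\bE[\abs U^2\mid Y]\le C(1+\abs Y^2)$.
Also $\bE[\abs Y^2\mid U]\le C+2\epsilon\abs U^2$.
With $\Psi(u)=1+\abs u^2$, it follows that
\[
\bE[\Psi(U')\mid U]\le C_1+C_1\epsilon\Psi(U),
\]
where $C_1\ge1$ does not depend on $\epsilon$.
Fix $\epsilon=1/(4C_1)$, and put $D=\{\Psi\le4C_1\}$.
By the arithmetic-geometric mean inequality and the symmetry of $(U,U')$,
\[
\bE f(U)f(U')\le\bE\Bigl[f(U)^2\frac{\Psi(U')}{\Psi(U)}\Bigr]\le\tfrac12\bE f(U)^2+C_1\bE[f(U)^2;U\in D].
\]
Consequently,
\begin{equation}\label{eq_lyap}
\tfrac12\bE f(U)^2\le\mathcal E(f)+C_1\bE[f(U)^2;U\in D].
\end{equation}
The density of $(U,U')$ with respect to the product of its marginals is
\[
\int\frac{p(\epsilon,\sqrt\epsilon u;1,y)\,p(\epsilon,\sqrt\epsilon u';1,y)}{p(0,0;1,y)}\,dy,
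\]
which is at least $c$ on $D\times D$.
Also $\bP(U\in D)\ge c$.
After subtracting a constant from $f$, we may assume $\bE[f(U);U\in D]=0$.
Then $\mathcal E(f)\ge c\,\bE[f(U)^2;U\in D]$, and \eqref{eq_lyap} gives the required bound.
\end{proof}

\begin{remark}\label{rem_adj}
Condition \ref{cond4} holds for divergence form operators with bounded measurable coefficients \cite{Aronson}, and for $L=a^{ij}D_{ij}$ with coefficients of Dini mean oscillation \cite{DEK21,KLS}.
It also covers the double divergence form operator $L^*u=D_{ij}(a^{ij}u)$ of \cite{DKK25c}.
Indeed, after a change outside a large ball we may assume that the coefficients are periodic.
Let $W$ be the periodic invariant density. It is bounded above and below by the Gaussian bounds.
Then $W(y)p(t,y,x)/W(x)$ is the transition density associated with $u\mapsto W^{-1}L^*(Wu)$, and it satisfies Condition \ref{cond4}.
\end{remark}

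Theorem \ref{main1} now follows from Theorem \ref{thm_wiener} and Lemmas \ref{lem_series}, \ref{lem_levy}, \ref{lem_hilbert}, \ref{lem_rcd}, and \ref{lem_gauss}.

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion follows from Theorem \ref{main1} and Lemma \ref{lem_cont}.
The strong Feller property under Conditions \ref{cond2} and \ref{cond3} is contained in \eqref{eq_two}.
For \eqref{eq_modulus}, apply \eqref{eq_usc} with $r=t_l$ and $t=t_n$.
Then estimate $P_rh(x)-P_rh(x_0)$ by \eqref{eq_two}, and $P_rh(x_0)$ by \eqref{eq_upper}.
\end{proof}

We close with two operations that preserve the criterion.
The second yields nonlocal operators with variable coefficients and of arbitrarily low order.
For example, it covers $-\phi(-L)$ for any Bernstein function $\phi$, where $L$ is a divergence form operator with bounded measurable coefficients or the Laplacian of a complete manifold with nonnegative Ricci curvature.

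\begin{proposition}
Condition \ref{condM}, and hence Theorem \ref{thm_wiener}, holds for each of the following processes.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item A finite or countable product of independent processes that satisfy Condition \ref{condM} with the same $m$.
\item The process $Y_t=X_{\eta_t}$, where $X$ is time-homogeneous and satisfies \eqref{eq_power} for all $0<s\le t<\infty$, and $\eta$ is an independent subordinator.
\end{enumerate}
\end{proposition}
\begin{proof}
For finitely many independent pairs, the maximal correlation of the two vectors is the largest of the individual maximal correlations \cite{Wits75}.
Functions of finitely many coordinates are dense in $L^2$, so (a) follows.

For (b), let $n=2^m$, and let $\xi_1,\ldots,\xi_n$ be the increments of $\eta$ over $n$ equal subintervals of $[0,t]$.
Put $\Phi=f(Y_t)$ and $\Phi'=\bE[\Phi\mid\xi_1,X_{\xi_1}]$.
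Then
\[
\Var\bE[\Phi\mid Y_{t/n}]\le\Var\Phi'=\Var\bE[\Phi\mid\xi_1]+\bE\Var(\Phi'\mid\xi_1).
\]
Since $\bE[\Phi\mid\xi_1,\ldots,\xi_n]$ is a function of $\eta_t$, Lemma \ref{lem_levy} bounds the first term by $n^{-1}\Var\Phi$.

The variable $\Phi'$ is the average of $P_rf(X_{\xi_1})$ over the law of $r=\xi_2+\dots+\xi_n$.
Put $v(r)=\Var f(X_r)$.
By convexity of the variance and \eqref{eq_power}, the second term is at most $N\,\bE[(\xi_1/\eta_t)^\theta v(\eta_t);\eta_t>0]$.
Exchangeability and Jensen's inequality give $\bE[(\xi_1/\eta_t)^\theta\mid\eta_t]\le n^{-\theta}$ on $\{\eta_t>0\}$.
Also $\bE v(\eta_t)\le\Var\Phi$.
Thus $\varrho(Y_{t/n},Y_t)^2\le n^{-1}+Nn^{-\theta}$, which is at most $1/64$ when $m$ is large.
\end{proof}

\end{document}
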